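\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\subw}{\operatorname{subw}}
\newcommand{\dw}{\operatorname{dw}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\TD}{\mathcal{T}}
\newcommand{\OUT}{\mathrm{OUT}}

\title{Dynamic Enumeration of Arbitrary Joins\\ in Submodular-Width Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how fast a conjunctive query can be maintained under insertions and deletions of tuples, if its results must be enumerable with constant delay after every update. Encoding time by extra variables turns a query $Q$ into finitely many static queries. Let $\dw(Q)$ be their largest submodular width minus one. A known reduction shows that an update exponent below $\dw(Q)$ would give a static algorithm that beats submodular width. Algorithms attaining this exponent were known only for special queries.

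We attain it for every conjunctive query, including cyclic queries and queries with projections. For every $\eps>0$ we give a deterministic data structure with $O(n^{\dw(Q)+\eps})$ amortized update time and $O(1)$ worst-case delay, where $n$ is the size of the database. This determines the optimal update exponent of combinatorial algorithms for every query without self-joins, provided that submodular width is optimal for static evaluation. As applications, we compute the exponent of every cycle query and obtain exact multiway similarity joins under the $\ell_1$ and $\ell_\infty$ metrics.
\end{abstract}

\section{Introduction}

The result of a join can be much larger than its input, and one update can change much of that result. A dynamic data structure should therefore store the result implicitly and list it on request. It has \emph{delay} $\delta$ if it lists every result exactly once and spends at most $\delta$ time before the first result, between two results, and after the last one~\cite{BDG07}. The basic question is how small the update time can be when the delay is constant.

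Agarwal, Hu, Sintos, and Yang~\cite{AHSY21} studied dynamic enumeration for similarity joins. They obtained polylogarithmic update time and delay for the exact join of two point sets under $\ell_1$ and $\ell_\infty$, and for approximate triangle joins. They also pointed out that the question is unresolved even for equality joins: square-root update time was known for a few queries, and it was unclear how far such bounds extend. In this paper we address the question for all conjunctive queries. Exact multiway similarity joins follow as a special case.

A \emph{conjunctive query} has the form
\[
Q(F)=R_1(X_1)\wedge\dots\wedge R_m(X_m),
\]
where each \emph{atom} $R_i(X_i)$ has a nonempty set $X_i$ of variables, $V=\bigcup_iX_i$, and $F\subseteq V$. We write $x[S]$ for the restriction of an assignment $x$ to $S$. A \emph{solution} is an assignment $x$ on $V$ with $x[X_i]\in R_i$ for all $i$. The \emph{results} are the restrictions $x[F]$ of solutions. The query is \emph{full} if $F=V$ and \emph{Boolean} if $F=\emptyset$. We assume that the relations $R_i$ are distinct. Our upper bounds extend to self-joins by keeping one copy of a relation for each of its atoms.

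An update inserts or deletes one tuple, and $n$ denotes the current number of tuples. We work on a word RAM, and each value occupies $O(1)$ words. Hidden constants may depend on $Q$ and $\eps$, and $\Ot$ hides polylogarithmic factors.

\subsection{Previous results}

\paragraph{Static evaluation.}
Marx~\cite{Marx13} introduced the submodular width $\subw(Q)$, and Berkholz and Schweikardt~\cite{BS19} used it for enumeration. The PANDA algorithm~\cite{PANDA} evaluates $Q$ in time $\Ot(n^{\subw(Q)}+\OUT)$, where $\OUT$ is the number of results. Jaguar and Guanaco~\cite{Jaguar,Guanaco} reach essentially the same bound by other methods. The exponent $\subw(Q)$ has been conjectured to be optimal for \emph{combinatorial} algorithms, meaning informally those that avoid fast matrix multiplication; see~\cite{AKOS24,HL26}.

\paragraph{Special queries under updates.}
The q-hierarchical queries admit constant update time and delay~\cite{BKS17,IUV17}. Under the online matrix-vector conjecture, every other query needs update time or delay $n^{1/2-o(1)}$~\cite{BKS17}. Update time $O(n^{1/2})$ is known for the triangle~\cite{KNNOZ20}, and $O(n^{2/3})$ for counting $4$-cycles~\cite{HHH22}. Assadi and Shah~\cite{AS25} slightly improved the latter exponent using fast matrix multiplication. See~\cite{KNOZ20} for trade-offs for hierarchical queries and~\cite{WH26} for queries with aggregation.

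\paragraph{General queries under updates.}
The closest work is that of Abo Khamis, Kara, Olteanu, and Suciu~\cite{AKOS24}. Building on~\cite{ACKO22}, they extend a full query by variables that encode the lifespans of tuples. Their update exponent is the \emph{fractional hypertree width} of the extension minus one. Their conditional lower bound is its \emph{submodular width} minus one. The gap between these two widths is unbounded in general~\cite{Marx13,PANDA}, and the two bounds already differ for the $4$-cycle. Recently, Abo Khamis, Chmielewski, Draghici, Kara, and Olteanu~\cite{HL26} gave a general method for join queries based on heavy-light partitioning of the input relations. It is known to be optimal for particular queries, such as the path with four edges. To our knowledge, no earlier algorithm is known to meet the lower bound for all queries.

\subsection{Our results}

A \emph{decomposition} of $Q$ is a tree whose nodes $u$ carry \emph{bags} $\chi(u)\subseteq V$ such that: (1) every $X_i$ lies in some bag; (2) the nodes whose bags contain a given variable are connected; and (3) some nonempty connected set of nodes, called the \emph{core}, has bags whose union is exactly $F$. These are the free-connex tree decompositions. A \emph{polymatroid} is a monotone submodular function $h:2^V\to\mathbb{R}$ with $h(\emptyset)=0$. The submodular width is
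\[
\subw(Q)=\max_{h}\ \min_{\tau}\ \max_{u\in\tau}\ h(\chi(u)),
\]
where $h$ ranges over polymatroids with $h(X_i)\le1$ for all $i$, and $\tau$ ranges over decompositions. It is always at least $1$. Only the set of bags of $\tau$ matters here. We therefore fix a finite family $\TD(Q)$ with one decomposition for each set of bags that occurs.

Let $Z=\{Z_1,\dots,Z_m\}$ be new variables, called \emph{stamps}. For a permutation $\sigma$ of the atoms, the \emph{stamped query} is
\[
Q^\sigma(F\cup Z)=\bigwedge_{i=1}^m\widehat R_i(Z_1,\dots,Z_i,X_{\sigma(i)}).
\]
For full queries, these are the components of the multivariate extension of~\cite{AKOS24}. We define the \emph{dynamic width} as
\[
\dw(Q)=\max_\sigma\ \subw(Q^\sigma)-1 .
\]
It is a rational number that can be computed by solving finitely many linear programs. Polymatroids that ignore the stamps show that $\dw(Q)\ge\subw(Q)-1$. Adding $Z$ to every bag shows that $\dw(Q)\le\subw(Q)$. Table~\ref{tab} lists our bounds.

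\begin{table}[t]
\centering
\begin{tabular}{|l|l|c|c|}
\hline
Query & Updates & Update time & Delay\\
\hline
any $Q$ & insert, delete & $O(n^{\dw(Q)+\eps})$ & $O(1)$\\
any $Q$ & insert, delete & $\Ot(n^{\dw(Q)})$ & $\Ot(1)$\\
any $Q$ & insert & $O(n^{\subw(Q)-1+\eps})$ & $O(1)$\\
\hline
$5$-cycle & insert, delete & $O(n^{3/4+\eps})$ & $O(1)$\\
$\ell_1/\ell_\infty$ join with pattern $G$ & insert, delete & $O(n^{\dw(Q_G)+\eps}\log^{O(1)}U)$ & $O(1)$\\
\hline
\end{tabular}
\caption{All structures are deterministic. Update times are amortized and delays are worst-case. The space is at most $n$ times the update bound. In the last row, coordinates are integers bounded by $U$, and $Q_G$ is defined in Section~\ref{sec:sim}.}
\label{tab}
\end{table}

\paragraph{Arbitrary conjunctive queries.}
Our main result, Theorem~\ref{thm:main}, achieves update exponent $\dw(Q)$ for every $Q$. Any smaller exponent would beat submodular width on one of the static queries $Q^\sigma$ (Theorem~\ref{thm:lower}). That reduction uses an update sequence that is known in advance. So if submodular width is optimal, knowing the future does not improve the exponent of a combinatorial algorithm. Under the same assumption, combinatorial update time $O(n^{1/2+\eps})$ for every $\eps>0$ is possible exactly when $\dw(Q)\le 1/2$. This answers the question raised in~\cite{AHSY21}.

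Our upper bounds are unconditional. Their optimality is conditional and is claimed only for combinatorial algorithms, a restriction that is necessary by~\cite{AS25}. We do not maintain the number of results.

\paragraph{Cycles and similarity joins.}
Cycles of length $3$, $4$, and $5$ have dynamic width $1/2$, $2/3$, and $3/4$, and all longer cycles have dynamic width $1$ (Section~\ref{sec:cycles}). For these queries, optimality needs only the combinatorial clique conjecture. We are not aware of an earlier bound of $3/4$ for the $5$-cycle; the exponent given by~\cite{AKOS24} is $1$. Section~\ref{sec:sim} treats exact similarity joins with any pattern of distance constraints.

\paragraph{High-level framework.}
The construction has three parts. First, we evaluate a query in submodular-width time while its tuples arrive one by one (Section~\ref{sec:cover}). We keep tables that only grow, such that every solution lies in the tables of the bags of some decomposition. The rules that fill the tables imitate the Kolmogorov--Levin proof of symmetry of information~\cite{ZL70}. Reading a polymatroid off the tables, with a small concave correction, goes back to Marx~\cite{Marx13}; see also~\cite{Jaguar}. Here we obtain a separate polymatroid for each solution.

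Second, we group the tuples into blocks by the method of Bentley and Saxe~\cite{BS80} and use block names as stamps. The stamped queries then receive only insertions.

Third, we must keep track of which table entries still extend to solutions. This is the main difficulty. A table over old tuples can keep growing in response to new tuples. An entry can therefore lose its last witness and regain one many times, and propagating all these changes is too expensive. We instead pass explicit witnesses through a network in which each wire holds at most one. A tuple may take part in only a limited number of witnesses in each block, so its deletion does limited damage. When it reaches the limit, we insert it into a new block and leave its old witnesses in place. A counting argument shows that this causes few additional insertions. A related use of congestion limits appears in dynamic shortest paths~\cite{PW20}.

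\section{Covering a Growing Join}
\label{sec:cover}

Fix a query $Q$ with $m$ atoms and $v$ variables, and a rational constant $w\ge\subw(Q)$. The relations start empty and receive at most $M$ insertions in total, where $M\ge2$ is known in advance. A \emph{cover} consists of a table $T(S)$ of assignments on $S$ for each $S\subseteq V$, with the following property: for every solution $x$ there is a $\tau\in\TD(Q)$ such that $x[\chi(u)]\in T(\chi(u))$ for all nodes $u$ of $\tau$. The tables may also contain assignments that belong to no solution.

\paragraph{Data structure.}
Set
\begin{align*}
J_0&=\lceil w(\lceil\log_2M\rceil+1+2v^2)\rceil, & \Lambda&=m+2\cdot4^vJ_0^2,\\
L&=\lceil\log_\Lambda M\rceil, & J&=\lceil w(L+1+2v^2)\rceil .
\end{align*}
Then $L+2\le J\le J_0$ and $\Lambda=O(\log^2M)$. Since $\Lambda^L\le M\Lambda$, we have
\[
\Lambda^J\le M^w\Lambda^{1+w(2+2v^2)}=\Ot(M^w).
\]

For each $S\subseteq V$ and $1\le j\le J$ we keep a set $T[S,j]$ of assignments on $S$, initially empty. We let $T(S)=\bigcup_jT[S,j]$. For $S\subseteq B$ and an assignment $s$ on $S$, the \emph{group} of $s$ in $T[B,j]$ is the list of all $b\in T[B,j]$ with $b[S]=s$, in order of arrival. All nonempty groups and their lengths are stored in balanced search trees.

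\paragraph{Update.}
After each insertion we apply the following rules until they add nothing new. There is one rule for each choice of the indicated sets and integers, with $q\ge0$. Rules that mention a table index outside $\{1,\dots,J\}$ are omitted.
\begin{description}
\item[Input$(i)$.] Every tuple of $R_i$ is added to $T[X_i,L+1]$.
\item[Project$(S,B,j,q)$, for $S\subseteq B$.] Every assignment $s$ on $S$ whose group in $T[B,j]$ has length at least $\Lambda^q$ is added to $T[S,j-q+1]$.
\item[Join$(A,i,B,j,q)$.] For every $a\in T[A,i]$ and every $b$ among the first $\Lambda^q$ members of the group of $a[A\cap B]$ in $T[B,j]$, the assignment $a\cup b$ is added to $T[A\cup B,i+q+1]$.
\end{description}
An \emph{instance} of a rule is a tuple, an assignment $s$, or a pair $(a,b)$ that meets its condition. Tables only grow and groups grow at the end, so an instance remains an instance. Derived assignments wait in a queue and are added one at a time, unless already present.

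\paragraph{Complexity analysis.}
The rules depend on each other cyclically, but the extra $1$ in each target index keeps the tables small.

\begin{lemma}\label{lem:size}
At all times, $|T[S,j]|\le\Lambda^j$, and every rule with target $T[S,j]$ has at most $\Lambda^{j-1}$ instances.
\end{lemma}
\begin{proof}
Suppose that all size bounds hold at some moment. An input rule has at most $M\le\Lambda^L$ instances. Project$(S,B,j,q)$ has at most $\Lambda^{j-q}$ instances, since distinct groups are disjoint. Join$(A,i,B,j,q)$ has at most $\Lambda^{i+q}$ instances. So the bounds on instances hold at that moment.

A given table $T[S,j]$ is the target of at most $m+2^vJ+4^vJ^2\le\Lambda$ rules, because $q$ is determined by the target and the other parameters. Every member of the table, and every assignment waiting to be added to it, comes from a current instance of one of these rules. Thus the table has at most $\Lambda\cdot\Lambda^{j-1}$ members after the next addition. The lemma follows by induction on the additions.
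\end{proof}

There are $\Ot(1)$ rules. When an assignment is added to a table, we append it to its groups and inspect each rule that reads the table. A projection instance appears when a group reaches length $\Lambda^q$. For a join rule, a new $a$ is paired with the first $\Lambda^q$ members of the matching group in $T[B,j]$. A new $b$ at position at most $\Lambda^q$ in its group is paired with the whole matching group in $T[A,i]$. Every pair scanned is an instance, and each instance is generated at most twice. By Lemma~\ref{lem:size}, the total time is $\Ot(\Lambda^J)=\Ot(M^w)$.

\paragraph{Correctness analysis.}
We now show that the rules derive enough assignments.

\begin{lemma}\label{lem:cover}
When no rule adds anything new, the tables $T(S)$ form a cover.
\end{lemma}
\begin{proof}
Fix a solution $x$. Let $c(S)$ be the least $j$ with $x[S]\in T[S,j]$, or $J+1$ if there is none. Upper bounds on $c$ that exceed $J$ hold trivially, so the omission of rules with target index above $J$ does not affect the inequalities below.

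The input rules give $c(X_i)\le L+1$. Projection with $q=0$ gives
\begin{equation}\label{eq:mono}
c(S)\le c(B)+1\qquad\text{for }S\subseteq B.
\end{equation}
We claim that for all $A,B\subseteq V$,
\begin{equation}\label{eq:sub}
c(A\cup B)+c(A\cap B)\le c(A)+c(B)+3.
\end{equation}
If $c(A)=J+1$, then $c(A\cup B)\le c(A)$, and the claim follows from~\eqref{eq:mono}. The case $c(B)=J+1$ is symmetric. Otherwise the group of $x[A\cap B]$ in $T[B,c(B)]$ contains $x[B]$. Choose $q\ge0$ so that its length lies in $[\Lambda^q,\Lambda^{q+1})$. Lemma~\ref{lem:size} gives $q\le c(B)$. The projection rule with parameter $q$ gives $c(A\cap B)\le c(B)-q+1$. The join rule with parameter $q+1$ gives $c(A\cup B)\le c(A)+q+2$. Adding the two proves~\eqref{eq:sub}.

Let $\psi(S)=2|S|(2v-|S|)$, so $0\le\psi\le2v^2$. Adding a variable to $S$ increases $\psi$ by at least $2$, and
\[
\psi(A)+\psi(B)-\psi(A\cup B)-\psi(A\cap B)=4\,|A\setminus B|\,|B\setminus A|.
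\]
The right side is at least $4$ when $A$ and $B$ are incomparable. By~\eqref{eq:mono} and~\eqref{eq:sub}, the nonnegative function $c+\psi$ is monotone and submodular. Lowering its value at $\emptyset$ to $0$ preserves both properties. We obtain a polymatroid $h$ with $h(X_i)\le L+1+2v^2$ for all $i$.

Apply the definition of $\subw(Q)$ to $h/(L+1+2v^2)$. It gives a $\tau\in\TD(Q)$ whose bags $B$ all satisfy $h(B)\le w(L+1+2v^2)\le J$. For a nonempty bag, $c(B)\le h(B)\le J$. Also $c(\emptyset)\le L+2\le J$. Hence $x[B]\in T(B)$ for every bag $B$ of $\tau$.
\end{proof}

\begin{theorem}\label{thm:cover}
Let $w\ge\subw(Q)$. Under at most $M$ insertions, one can maintain a cover for $Q$ whose tables only grow, in $\Ot(M^w)$ total time and space.
\end{theorem}

\section{Fully Dynamic Enumeration}
\label{sec:dyn}

Fix $Q$ and let $w=\dw(Q)+1$, so that $w\ge\subw(Q^\sigma)$ for every $\sigma$. We call a pair $(i,t)$, where $t$ is an assignment on $X_i$, a \emph{fact}. It is \emph{present} if $t\in R_i$.

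We work in phases. A phase that begins with $n_0$ present facts inserts them into an empty structure and then serves the next $\lfloor n_0/2\rfloor+1$ updates. It therefore suffices to handle at most $N=2n_0+2$ updates to an empty database, with $N$ known. Within a phase, a search tree renames the values as integers of size $O(N)$, and an array translates them back.

Let $k=O(\log N)$ be a positive integer, to be chosen later. Set
\[
P=(1+m(k+2))N,\qquad \Delta=\lceil(P+1)^{1/k}\rceil,\qquad M=k^m\Delta P .
\]
Then $\Delta=O(N^{1/k})$ and $M=\Ot(N^{1+1/k})$.

\subsection{Blocks and stamps}

\paragraph{Blocks.}
There are $k$ levels, numbered $0,\dots,k-1$. Each holds at most one \emph{current block}, which is a set of present facts. A fact may lie in several current blocks.

Facts enter blocks through \emph{promotions}. Suppose that the $p$-th promotion concerns the fact $f$, and let $j$ be the largest integer such that $\Delta^j$ divides $p$. We \emph{retire} the blocks on levels $0,\dots,j$. We then create a block on level $j$, named $p$, that contains their facts and $f$.

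Lemma~\ref{lem:count} will show that there are at most $P$ promotions. As long as $p\le P<\Delta^k$, the level $j$ exists. Levels $0,\dots,j$ are emptied whenever $\Delta^{j+1}$ divides the promotion number, so a block on level $j$ has at most $\Delta^{j+1}$ facts. The first $P$ promotions create at most $P/\Delta^j$ blocks on level $j$. Hence the blocks they create have total size at most $k\Delta P$.

\paragraph{Stamps.}
For each $\sigma$ we run Theorem~\ref{thm:cover} on $Q^\sigma$, with the above $M$ and $w$. Call its tables $T^\sigma(S)$. Right after creating a block $\beta$, we insert
\[
(z_1,\dots,z_{i-1},\beta,t)\quad\text{into }\widehat R_i
\]
for every $i$, every fact $(\sigma(i),t)\in\beta$, and every sequence $z_1,\dots,z_{i-1}$ of current blocks. The sequence may repeat blocks and may include $\beta$. Stamped tuples are never deleted. During the first $P$ promotions, each $Q^\sigma$ receives at most $k^{m-1}\cdot k\Delta P=M$ insertions.

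\subsection{The witness network}

\paragraph{Data structure.}
Consider a permutation $\sigma$ and a decomposition $\tau\in\TD(Q^\sigma)$. Some bag contains the last atom, and hence all of $Z$. Every stamp also occurs in the core, so the core node nearest to that bag contains $Z$. Root $\tau$ at this node. Let $\sep(u)$ be the intersection of $\chi(u)$ with the bag of the parent of $u$, and let $\sep(\mathrm{root})=Z$. Let $V_u$ be the union of the bags in the subtree of $u$. Assign each atom of $Q^\sigma$ to one node whose bag contains its variables. Since the root contains every stamp, connectivity gives
\begin{equation}\label{eq:stamp}
Z_i\in\sep(u)\quad\text{whenever }\widehat R_i\text{ is assigned to a node in the subtree of }u.
\end{equation}

We maintain a directed network with three kinds of gates. A \emph{source} is a pair $(\beta,f)$ of a block name and a fact. Sources are shared by all $\sigma$ and $\tau$. The other gates are kept separately for each $\sigma$ and $\tau$. For every node $u$ and every $a\in T^\sigma(\chi(u))$ there is an \emph{AND gate} $(u,a)$, with the following wires:
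\begin{itemize}
\item one out-wire, to the \emph{OR gate} $\langle u,a[\sep(u)]\rangle$;
\item for each child $u'$ of $u$, an in-wire from the OR gate $\langle u',a[\sep(u')]\rangle$;
\item for each atom $\widehat R_i$ assigned to $u$, an in-wire from the source $\bigl(a[Z_i],(\sigma(i),a[X_{\sigma(i)}])\bigr)$.
\end{itemize}
An AND gate and its wires are created when $a$ enters the table. Other gates are created when first mentioned. Gates and wires are never removed.

Each table entry causes $O(1)$ wires. Lemma~\ref{lem:size} therefore gives a number $W=\Ot(M^w)$, known in advance, that bounds the number of wires during the first $P$ promotions. We take $W\ge N$ and set
\[
\kappa=\lceil W/N\rceil .
\]

\paragraph{Tokens.}
Each source has a \emph{supply} of \emph{units}, which is zero by default. When a block $\beta$ is created, each source $(\beta,f)$ with $f\in\beta$ receives $\kappa$ units. A \emph{token} consists of a set of units and an assignment. A wire is either \emph{empty} or \emph{full}, and a full wire holds exactly one token. New wires are empty. Gates \emph{fire} as follows.
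\begin{itemize}
\item A source with positive supply and an empty out-wire takes one unit from its supply. It places on that wire a token with this unit and the empty assignment. If this was its last unit, the source becomes \emph{exhausted}.
\item An OR gate with a full in-wire and an empty out-wire moves the token from the former to the latter.
\item An AND gate $(u,a)$ whose in-wires are all full and whose out-wire is empty takes the tokens off its in-wires. It places on the out-wire a single token, holding all their units and the union of $a$ with their assignments.
\end{itemize}
Firing never copies or discards a unit. To \emph{close} a source, we set its supply to zero and \emph{destroy} every token that contains one of its units. Closing does not count as exhaustion.

\paragraph{Update.}
We keep a queue of facts waiting for promotion. It is empty between updates. To insert a fact, we put it in the queue. To delete a fact $f$, we remove it from each current block $\beta$ that contains it, and we close $(\beta,f)$.

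In both cases we then repeat the following until no gate can fire and the queue is empty.
\begin{enumerate}
\item If some gate can fire, fire it. If this exhausts a source $(\beta,f)$, put $f$ in the queue. The fact $f$ stays in $\beta$, and the tokens with units of this source stay in the network.
\item Otherwise, take a fact from the queue and promote it. Close all sources of the retired blocks, supply the sources of the new block, insert its stamped tuples, and extend the network.
\end{enumerate}
These operations preserve the following invariant.
\begin{quote}
$(*)$\quad Every present fact $f$ is in the queue, or lies in a current block $\beta$ such that $(\beta,f)$ has positive supply.
\end{quote}

Call an assignment $y$ on $V_u$ \emph{valid} if $y[X_{\sigma(i)}]\in R_{\sigma(i)}$ for every atom $\widehat R_i$ assigned in the subtree of $u$. This refers to the current database.

\begin{lemma}\label{lem:token}
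A token on a wire leaving $(u,a)$ or $\langle u,s\rangle$ carries a valid assignment $y$ on $V_u$ that extends $a$ or $s$, respectively. It has exactly one unit for each atom $\widehat R_i$ assigned in the subtree of $u$, and this unit comes from the source $\bigl(y[Z_i],(\sigma(i),y[X_{\sigma(i)}])\bigr)$.
\end{lemma}
\begin{proof}
Everything except validity follows by induction on the firings. At an AND gate $(u,a)$, the assignments being combined are compatible. Indeed, for a child $u'$, the set $V_{u'}$ meets $\chi(u)$ and the sets of the other children only inside $\sep(u')$, and the token from $u'$ agrees with $a$ there.

A unit in an existing token comes from a source that was supplied and has not been closed. The fact of such a source is present. So $y$ is valid.
\end{proof}

\paragraph{Complexity analysis.}
A fact can exhaust its new source immediately after a promotion, so even termination needs a proof. The next lemma is the key step.

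\begin{lemma}\label{lem:count}
During a phase there are at most $P$ promotions and $O(kW)$ firings.
\end{lemma}
\begin{proof}
Consider any finite initial part of the execution that does not begin promotion $P+1$. It creates at most $W$ wires. Every unit issued so far lies in a token of one of the following three kinds.

\emph{Tokens still in the network.} There are at most $W$ of them.

\emph{Tokens destroyed by the retirement of a block.} We claim that each wire loses at most one token in this way. By Lemma~\ref{lem:token} and~\eqref{eq:stamp}, a wire determines the blocks from which the units of any token on it come. This is also true of a wire leaving a source. Suppose that the retirement of $\beta$ destroys a token on some wire. Every later token on that wire would need a unit from a source of $\beta$. No such unit exists after the retirement, so the wire stays empty. Hence there are at most $W$ tokens of this kind.

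\emph{Tokens destroyed by the deletion of a fact.} A deletion closes at most $k$ sources, and each has issued at most $\kappa$ units. Hence there are at most $Nk\kappa$ tokens of this kind.

A token has at most $m$ units, so at most $m(2W+Nk\kappa)$ units have been issued. A source is exhausted at most once, and only after issuing $\kappa$ units. The number of exhaustions is therefore at most
\[
m\left(\frac{2W}{\kappa}+Nk\right)\le m(k+2)N .
\]
Together with the at most $N$ insertions, at most $P$ facts have entered the queue, counted with repetition. So the queue is empty whenever $P$ promotions have been made, and promotion $P+1$ never begins.

Finally, every token is the outcome of $O(1)$ firings: at most $m$ at sources and at most two for each node of its decomposition. Every firing contributes to a token of one of the three kinds. Thus there are $O(W+Nk\kappa)=O(kW)$ firings.
\end{proof}

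Each source and OR gate keeps a doubly linked list of its empty out-wires. Each OR gate also keeps such a list of its full in-wires. An AND gate has $O(1)$ wires. So a gate can be tested and fired in $O(1)$ time. A gate needs a new test only when it is created or supplied, or when one of its wires is created, filled, or emptied. A work list thus finds the gates that can fire, at $O(1)$ cost per event. Each source lists the units it has issued, and each unit points to its token, if it has one. The cost of closing a source is $O(1)$ plus the number of units it has issued.

The name of a gate has $O(\log N)$ bits. We store the gates in a trie of degree $O(N^{1/k})$ and depth $O(k)$, with an array at each trie node. A lookup takes $O(k)$ time, and an insertion takes $O(kN^{1/k})$ time. Blocks are stored in balanced search trees. By Theorem~\ref{thm:cover} and Lemma~\ref{lem:count}, the total time and space of a phase are
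\begin{equation}\label{eq:time}
\Ot(N^{1/k}M^w)=\Ot\bigl(N^{w+(w+1)/k}\bigr).
\end{equation}

\subsection{Enumerating the results}

\paragraph{Enumeration.}
Fix $\sigma$ and $\tau$. For a core node $u$, let $H_u$ be the union of the core bags in its subtree. Thus $H_{\mathrm{root}}=F\cup Z$. For an assignment $s$ on $\sep(u)$, define a set of assignments on $H_u$ by
\begin{equation}\label{eq:E}
E(u,s)=\bigcup_a\Bigl(\{y_a[H_u]\}\ \cup\ \bigl(\{a\}\Join E(u_1,a[\sep(u_1)])\Join\dots\Join E(u_r,a[\sep(u_r)])\bigr)\Bigr).
\end{equation}
Here $u_1,\dots,u_r$ are the children of $u$ in the core. The union ranges over all $a$ such that the wire from $(u,a)$ to $\langle u,s\rangle$ exists and is full, and $y_a$ is the assignment of the token on that wire. Every member of $E(u,s)$ extends $s$. The factors of the join share only variables fixed by $a$, so the join is a Cartesian product.

Given the gate $\langle u,s\rangle$, we can list $E(u,s)$ with $O(1)$ delay, by induction on the subtree of $u$. We walk through the list of full in-wires. For each $a$ we first report $y_a[H_u]$. If all factors are nonempty, we then list their product and skip $y_a[H_u]$ if it appears. The OR gates of the factors are reached through the in-wires of $(u,a)$, and a factor is nonempty exactly when its gate has a full in-wire. Different $a$ give disjoint sets, since $\chi(u)\subseteq H_u$. The stored token ensures that each $a$ yields an output, even if the product is empty. Formula~\eqref{eq:E} also gives a membership test with $O(1)$ trie lookups, because a candidate assignment determines $a$.

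For each $\sigma$, each $\tau\in\TD(Q^\sigma)$, and each sequence $z$ of $m$ current blocks, let
\[
E_{\sigma,\tau,z}=\{y[F]:y\in E(\mathrm{root},z)\}.
\]
Dropping the fixed stamps $z$ creates no duplicates. We thus have $O(k^m)$ sets, each with $O(k)$ delay and an $O(k)$-time membership test.

We list their union by the method of Durand and Strozecki~\cite{DS11}. To list $E'\cup E''$, run through $E'$. Report each element that is not in $E''$. For each element that is in $E''$, report the next element of $E''$ in its place. At the end, report the rest of $E''$. Adding our sets one at a time in the role of $E''$ lists their union without repetition, with delay $O(k^{m+1})$.

\paragraph{Correctness analysis.}
It remains to identify this union.

\begin{lemma}\label{lem:correct}
After every update, the union of the sets $E_{\sigma,\tau,z}$ is the set of results of $Q$.
\end{lemma}
\begin{proof}
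We first show, by induction on the subtree of $u$, that every member of $E(u,s)$ extends to a valid assignment on $V_u$. For $y_a[H_u]$ this is Lemma~\ref{lem:token}. For a member of the product, start with $y_a$. On each $V_{u_j}$, replace it by a valid extension of the chosen member of the $j$-th factor. The replacement agrees with $a$ on $\sep(u_j)$, so it does not affect atoms assigned outside the subtree of $u_j$. The new assignment is valid. At the root, a valid assignment restricts to a solution of $Q$. So only results are reported.

Conversely, let $x$ be a solution of $Q$. The queue is empty. By $(*)$, each fact $(i,x[X_i])$ lies in a current block in which its source has positive supply. Choose one such block for each atom, and let $\sigma$ order the atoms by the creation times of these blocks, oldest first. Call the blocks $z_1,\dots,z_m$ in this order. For $j<i$, the block $z_j$ was created no later than $z_i$ and is still current. It was therefore current right after $z_i$ was created, and the tuple $(z_1,\dots,z_i,x[X_{\sigma(i)}])$ was inserted into $\widehat R_i$. Thus $\hat x=(z,x)$ is a solution of $Q^\sigma$.

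By Theorem~\ref{thm:cover}, there is a $\tau\in\TD(Q^\sigma)$ for which all gates $(u,\hat x[\chi(u)])$ exist. We show from the leaves upward that their out-wires are full, using the fact that no gate can fire. Consider one of them. Its in-wires from sources are full, because these sources have positive supply. Each OR gate feeding it has a full in-wire by induction, so all out-wires of that OR gate are full. Hence all in-wires of the AND gate are full. As it cannot fire, its out-wire is full too.

Induction over the core, using the product term in~\eqref{eq:E}, now gives $\hat x[H_u]\in E(u,\hat x[\sep(u)])$ for every core node $u$. At the root, $x[F]\in E_{\sigma,\tau,z}$.
\end{proof}

A phase serves $\Theta(N)$ updates, and $N=\Theta(n+1)$ throughout it. We charge the cost~\eqref{eq:time} to these updates; the last phase can be charged to its predecessor. Choosing $k=\lceil(w+2)/\eps\rceil$ or $k=\lceil\log_2N\rceil$ gives our main result.

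\begin{theorem}\label{thm:main}
Let $Q$ be any conjunctive query and let $\eps>0$. There is a deterministic data structure of size $O(n^{1+\dw(Q)+\eps})$ that supports insertions and deletions in $O(n^{\dw(Q)+\eps})$ amortized time, starting from the empty database, and enumerates the results of $Q$ with $O(1)$ delay. Alternatively, one can obtain size $\Ot(n^{1+\dw(Q)})$, amortized update time $\Ot(n^{\dw(Q)})$, and delay $\Ot(1)$.
\end{theorem}

\paragraph{Insertions only.}
Without deletions we need neither blocks nor stamps. In each phase, apply Theorem~\ref{thm:cover} to $Q$ itself, with $M=N$ and $w=\subw(Q)$. Root each decomposition at any core node, and set $\sep(\mathrm{root})=\emptyset$. Use one source per fact, and give it an unlimited supply when the fact is inserted. No token is destroyed, so the number of firings is proportional to the number of wires, which is $\Ot(N^{\subw(Q)})$. Enumeration and its proof are as above, with the stamps omitted. This replaces fractional hypertree width by submodular width in the insertion-only bound of~\cite{AKOS24}.

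\begin{theorem}
Under insertions only, every conjunctive query $Q$ can be maintained deterministically with $O(n^{\subw(Q)-1+\eps})$ amortized update time and $O(1)$ delay, for every $\eps>0$.
\end{theorem}

\paragraph{Lower bound.}
The following reduction is due to~\cite{AKOS24} for full queries. We include it to show that it also allows projections. Take a static instance of $Q^\sigma$ with $n$ tuples. Build the trie of the stamp sequences $(z_1,\dots,z_m)$ that occur in $\widehat R_m$, and traverse it depth first, starting from an empty database for $Q$.

On entering the node $(z_1,\dots,z_i)$, insert into $R_{\sigma(i)}$ every $t$ with $(z_1,\dots,z_i,t)\in\widehat R_i$. On leaving the node, delete these tuples. At a leaf $z$, enumerate the results of $Q$ and attach $z$ to each. This reports every result of $Q^\sigma$ exactly once. Apart from sorting, it uses at most $2n$ updates and $n$ enumeration queries, on databases of size at most $n$.

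\begin{theorem}\label{thm:lower}
Suppose that $Q$ can be maintained with $O(n^\gamma)$ amortized update time and $\Ot(1)$ delay, where $\gamma\ge0$. Then every $Q^\sigma$ can be evaluated in time $\Ot(n^{1+\gamma}+\OUT)$. In particular, if $\gamma<\dw(Q)$, then some $Q^\sigma$ can be evaluated in time $\Ot(n^{\subw(Q^\sigma)-\eta}+\OUT)$ with $\eta>0$.
\end{theorem}

\section{Cycles and Similarity Joins}

We use two simple observations. If $Q$ is full or Boolean, the core condition does not affect the width of $Q^\sigma$. The core can be the whole tree in the first case, and an added bag $Z$ in the second. For such queries we may also ignore variables that occur in only one atom. We restore them by attaching each atom as a leaf bag, whose value is at most $1$.

\subsection{Cycle queries}
\label{sec:cycles}

Let $C_m$ be the full or Boolean query with variables $x_0,\dots,x_{m-1}$ and one atom for each edge $x_ix_{i+1}$, with indices modulo $m$. We write unions of variable sets by juxtaposition.

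\paragraph{Upper bound.}
Fix $\sigma$ and a polymatroid $h$ that is at most $1$ on every stamped atom. We ignore $Z_m$. For $m=3$, every remaining variable lies in at least two of the three atoms. By Shearer's inequality, which holds for all polymatroids, a single bag has value at most $3/2$.

Let $m\ge4$. If the last two atoms share a variable $x_i$, then $x_i$ and $Z_{m-1}$ occur in the same atoms, and we treat them as one variable. The last three atoms then contain all remaining stamps, and two of their edges are disjoint. So in every case there are two disjoint edges whose atoms contain the set $S$ of all remaining stamps.

The \emph{fan} at $x_i$ is the path of bags $\{x_i\}\cup S\cup e$, over the edges $e$ that avoid $x_i$. It is a decomposition whose bags have value at most $1+h(x_iS)$. The fan at an endpoint of one of the two edges gives the bound $2$ for every $m$.

For $m=4$, let the two edges be $x_1x_2$ and $x_3x_0$. If $h(S)\ge1/3$, a single bag has value at most $2-h(S)\le5/3$. If $h(x_iS)\le2/3$ for some $i$, the fan at $x_i$ gives $5/3$. Otherwise,
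\[
h(x_0x_1x_2S)\le h(x_0x_1S)+h(x_1x_2S)-h(x_1S)\le\tfrac43+1-\tfrac23=\tfrac53 .
\]
The same bound holds for $x_2x_3x_0S$ by symmetry, and these two bags form a decomposition.

For $m=5$, let the two edges be $x_1x_2$ and $x_4x_0$. Shearer's inequality for $x_0x_1$, $x_0S$, and $x_1S$ gives $h(x_0x_1S)\le3/2$. So if $h(x_3)\le1/4$, the three bags of the fan at $x_3$ have values at most $5/4$, $7/4$, and $5/4$. If $h(x_0S)\le3/4$ or $h(x_1S)\le3/4$, the corresponding fan gives $7/4$.

In the remaining case we use two bags. The first is the union of the two atoms at $x_3$, with value at most $2-h(x_3)\le7/4$. The second is $K=x_4x_0x_1x_2S$. If $h(S)\ge1/4$, then $h(K)\le2-h(S)\le7/4$. Otherwise,
\[
h(K)\le h(x_0x_1S)+(1-h(x_0S))+(1-h(x_1S))\le\tfrac54+\tfrac14+\tfrac14=\tfrac74 .
\]

\paragraph{Lower bound.}
We use clique embeddings~\cite{LVW18,FKZ23}. Suppose that the variables of $Q^\sigma$ carry subsets of a set of $t$ \emph{marks}, such that: (1) the variables carrying any one mark are connected through shared atoms; (2) any two marks occur together in some atom; and (3) each atom has at most $s$ marks. Let $h(A)$ be the number of marks on $A$, divided by $s$. This is a polymatroid that is at most $1$ on every atom. In any decomposition, the bags containing a given mark form a subtree, and these subtrees intersect pairwise. They therefore have a common node, and $\subw(Q^\sigma)\ge t/s$.

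In each of the following markings, the listed edges come last in $\sigma$, and unlisted variables carry no marks.
\begin{itemize}
\item $m=3$, with $t=3$ and $s=2$. The edges are $x_1x_2$ and $x_2x_0$. Put $a$ on $x_0$, $b$ on $x_1$, and $z$ on $Z_2$.
\item $m=4$, with $t=5$ and $s=3$. The edges are $x_1x_2$ and $x_3x_0$. Put $a_1,a_2$ on both $x_0$ and $x_3$, $b$ on $x_1$, $c$ on $x_2$, and $z$ on $Z_3$.
\item $m=5$, with $t=7$ and $s=4$. The edges are $x_1x_2$ and $x_4x_0$. Put $z$ on $Z_4$. The variables $x_0,\dots,x_4$ carry, in order,
\[
\{a_2,a_3\},\quad\{b_2,b_3\},\quad\{b_1,b_2,b_3\},\quad\{a_1,b_1\},\quad\{a_1,a_2,a_3\}.
\]
\item $m\ge6$, with $t=4$ and $s=2$. Split the variables into three arcs of at least two variables each, and mark the arcs $a$, $b$, and $c$. The edges are one from inside each arc. Put $z$ on $Z_{m-2}$.
\end{itemize}
These match the upper bounds.

A marking also encodes $t$-clique detection in a graph with $\nu$ vertices. A value of a variable is a map from its marks to vertices. Each stamped relation lists the tuples whose maps agree on common marks and send distinct marks to adjacent vertices. There are $O(\nu^s)$ tuples, and by (1) and (2) a solution exists exactly when the graph has a $t$-clique. Run the reduction of Theorem~\ref{thm:lower} until the first result. If update time and delay are $O(n^\gamma)$, this detects a $t$-clique in time $\Ot(\nu^{s(1+\gamma)})$. The \emph{combinatorial clique conjecture} states that no combinatorial algorithm does so in time $O(\nu^{t-\eta})$, for any $t\ge3$ and $\eta>0$.

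\begin{theorem}\label{thm:cycles}
We have $\dw(C_3)=1/2$, $\dw(C_4)=2/3$, $\dw(C_5)=3/4$, and $\dw(C_m)=1$ for $m\ge6$. Under the combinatorial clique conjecture, no combinatorial data structure for $C_m$ has both amortized update time and delay $O(n^\gamma)$ with $\gamma<\dw(C_m)$.
\end{theorem}

\subsection{Multiway similarity joins}
\label{sec:sim}

Fix a graph $G$ on $\{1,\dots,m\}$, a constant dimension $d$, and a metric $\phi\in\{\ell_1,\ell_\infty\}$. Let $A_1,\dots,A_m$ be sets of points in $\{0,\dots,U\}^d$, where $U\ge2$ fits in a word, and let $r$ be a fixed threshold. We may assume that $r$ is an integer between $0$ and $dU$. The \emph{similarity join with pattern $G$} consists of all $(a_1,\dots,a_m)\in A_1\times\dots\times A_m$ with $\phi(a_i,a_j)\le r$ for every edge $ij$ of $G$. The binary and triangle joins of~\cite{AHSY21} are the cases $K_2$ and $K_3$.

Let $Q_G$ be the full query with a variable $I_i$ for each vertex and a variable $Y_e$ for each edge. Its $i$-th atom has the variables $I_i$ and $Y_e$ for all edges $e$ at $i$.

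\paragraph{Reduction to a conjunctive query.}
We use the standard prefix encoding of inequalities; compare~\cite{ACKO22}. The condition $\phi(a,b)\le r$ is a conjunction of at most $2^d$ inequalities $\langle\xi,a\rangle<\langle\xi,b\rangle+r+1$. Here $\xi$ ranges over the signed coordinate vectors for $\ell_\infty$, and over $\{-1,1\}^d$ for $\ell_1$. After adding $dU$ to both sides, each inequality compares two nonnegative integers, which we write with the same number $O(\log U)$ of bits. The left one is smaller exactly when there is a string $p$ such that $p0$ is a prefix of the left integer and $p1$ is a prefix of the right one. Such a $p$ is unique.

For an edge $ij$ with $i<j$, points of $A_i$ supply the left sides and points of $A_j$ the right sides. A \emph{label} of a point chooses, for each inequality, one string $p$ that meets the condition on its side. A point has $\log^{O(1)}U$ labels. Two points share exactly one label if their distance is at most $r$, and none otherwise.

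For each $a\in A_i$, put into $R_i$ all tuples consisting of $a$ and one label of $a$ for each edge at $i$. The results of $Q_G$ then correspond one-to-one to the results of the similarity join. A point update causes $\log^{O(1)}U$ tuple updates, so Theorem~\ref{thm:main} applies.

\paragraph{Lower bound.}
For $\ell_\infty$, the reduction can be reversed. Take an instance of $Q_G$ with values in $\{0,\dots,D\}$, and set $r=2D$. Map each tuple to a point with two coordinates per edge $e=ij$, where $i<j$. If the tuple has $Y_e=y$, these coordinates are $(r+y,r-y)$ for a tuple of $R_i$ and $(y,-y)$ for a tuple of $R_j$. For tuples of all other relations they are $(D,D)$.

On these two coordinates, tuples of $R_i$ and $R_j$ are within distance $r$ exactly when they agree on $Y_e$. Tuples from any other pair of relations are always within distance $r$. One more coordinate stores the value of $I_i$, and a shift by $D$ makes all coordinates nonnegative. The results of the two problems again correspond one-to-one.

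\begin{theorem}
For every fixed $G$, $d$, and $\eps>0$, the exact $\ell_1$ or $\ell_\infty$ similarity join with pattern $G$ on $n$ points of $\{0,\dots,U\}^d$ can be maintained with $O(n^{\dw(Q_G)+\eps}\log^{O(1)}U)$ amortized update time and $O(1)$ delay. Conversely, maintaining $Q_G$ reduces, with constant overhead, to maintaining the $\ell_\infty$ join with pattern $G$ in dimension $2|E(G)|+1$.
\end{theorem}

\paragraph{Remark.}
If $G$ is a cycle of length $m$, then $Q_G$ is $C_m$ with one extra variable in each atom that occurs nowhere else. By Theorem~\ref{thm:cycles}, exact similarity joins along a triangle, a $4$-cycle, and a $5$-cycle have update exponents $1/2$, $2/3$, and $3/4$.

\end{document}
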